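\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}

\title{Non-fibered hyperbolic knots are persistently foliar}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every non-trivial Dehn surgery on a non-fibered hyperbolic knot in $S^3$ admits a co-oriented taut foliation. More generally, let $M$ be the exterior of a non-fibered hyperbolic knot in an integer homology sphere. Then every boundary slope of $M$ is CTF-detected, and all but at most one are strongly CTF-detected. This proves the L-space knot conjecture of Delman--Roberts for non-fibered hyperbolic knots.
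\end{abstract}

\maketitle

\section{Introduction}

The L-space conjecture \cite{BGW,J15} predicts that an irreducible rational homology sphere admits a co-oriented taut foliation exactly when it is not an L-space. For Dehn fillings and for toroidal manifolds, this is a question about slopes.

\begin{defn}[\cite{BGH}, Definition 5.1]
Let $M$ be a 3-manifold with torus boundary. A slope $[\alpha]$ is \emph{CTF-detected} if $M$ has a co-oriented taut foliation transverse to $\partial M$ which meets $\partial M$ in a suspension foliation of slope $[\alpha]$. It is \emph{strongly CTF-detected} if this boundary foliation can be taken linear.
\end{defn}

A knot in $S^3$ is \emph{persistently foliar} in the sense of Delman--Roberts \cite{DR21} if every non-meridional slope is strongly CTF-detected. Their \emph{L-space knot conjecture} says that this holds exactly for the knots with no non-trivial L-space surgery and no reducible surgery. L-space knots are fibered \cite{Gh,Ni}, so every non-fibered hyperbolic knot is expected to be persistently foliar.

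For a general non-trivial knot, Gabai \cite{G87b} realised the slope $0$, and Li--Roberts \cite{LR} realised an interval around $0$ that depends on the knot. All non-meridional slopes have been realised for the non-L-space knots in various families. These include alternating and Montesinos knots (see \cite{DR20}), many composite knots \cite{DR21}, knots with suitable diagrams \cite{Sa}, $(1,1)$ knots \cite{Ly2}, and knots covered by Dunfield's computations \cite{Du}. We prove the following.

\begin{thm}\label{thm:main}
Let $M$ be the exterior of a non-fibered hyperbolic knot in an integer homology sphere. Then every slope of $\partial M$ is CTF-detected, and all but at most one are strongly CTF-detected.
\end{thm}

A strongly detected rational slope gives a taut foliation of the Dehn filling. Since $S^3$ has none, the exceptional slope of a knot in $S^3$ is the meridian.

\begin{cor}
Every non-fibered hyperbolic knot in $S^3$ is persistently foliar. In particular, all its non-trivial surgeries admit co-oriented taut foliations.
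\end{cor}

By \cite{BGH} and \cite{Ly1}, a union of two knot manifolds has a co-oriented taut foliation if and only if the gluing matches two rational CTF-detected slopes. The rational longitude is always detected \cite{G83}. For our knots the criterion is therefore always met.

\begin{cor}
Let $M$ be as in Theorem~\ref{thm:main} and let $M'$ be any knot manifold. Then $M\cup_f M'$ admits a co-oriented taut foliation for every gluing map $f$.
\end{cor}

Theorem~\ref{thm:main} is the combination of two independent results. Throughout, $G=\pi_1(M)$ and $P=\pi_1(\partial M)$. A subgroup $K\le\Gamma$ is \emph{relatively convex} if $\Gamma/K$ has a $\Gamma$-invariant total order.

\begin{thm}\label{thm:order}
If $M$ is as in Theorem~\ref{thm:main}, then $P$ is relatively convex in $G$.
\end{thm}

\begin{thm}\label{thm:fol}
Let $M$ be the exterior of a hyperbolic knot in an integer homology sphere. If $P$ is relatively convex in $G$, then the conclusion of Theorem~\ref{thm:main} holds.
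\end{thm}

Boyer--Clay \cite{BC} showed that if $P$ is not cofinal in some left order, then every slope is weakly order-detected. Theorem~\ref{thm:fol} turns the same hypothesis into foliations (see the end of section~\ref{sec:2}). It applies to fibered knots as well, but we do not verify its hypothesis for them, and we do not treat satellite knots.

For Theorem~\ref{thm:order}, we circularly order the lifts of the two sides of a minimal genus Seifert surface. The order starts on a non-product solid torus at the bottom of a hierarchy and is carried upwards. The induction uses Juh\'asz's polytope \cite{J10}, and the amalgamation step is a back-and-forth argument in the spirit of Bludov--Glass \cite{BG}.

For Theorem~\ref{thm:fol}, we grow regions from the cusps of the universal cover in the order given by $G/P$, minimising $-\chi+\varepsilon\cdot\text{weight}$. The order lets us compare a region with its earlier translates, and this replaces averaging over an invariant measure. We obtain a lamination with taut guts that misses $\partial M$, and finish as Gabai does in \cite{G87a}. The exchange arguments come from \cite{MY,FHS,JR}, and the general scheme resembles that of Aubry--Mather theory \cite{Ba}. Li \cite{Li} constructed taut foliations from left orders in Heegaard genus two by a different method.

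\medskip
\textbf{Organisation of the paper.} Section~\ref{sec:2} proves Theorem~\ref{thm:order}. Section~\ref{sec:3} introduces minimal regions and proves the basic inequality. Section~\ref{sec:4} builds an invariant chain of normal surfaces. Section~\ref{sec:5} turns it into foliations and proves Theorem~\ref{thm:fol}.

\section{Circular orders and the peripheral subgroup}\label{sec:2}

Call a sutured manifold $(N,\gamma)$ \emph{admissible} if it is connected, taut and balanced, $H_2(N)=0$, and $\pi_1(N)$ contains no $\Z^2$. The components of a taut decomposition of $N$ along a surface without closed components are again admissible. A \emph{positive} or \emph{negative label} is a component of the preimage of $R_+$ or $R_-$ in the universal cover. Let $\Lambda(N)$ be the set of all labels.

\begin{prop}\label{prop:circ}
If $N$ is admissible, then $\Lambda(N)$ has a $\pi_1(N)$-invariant circular order.
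\end{prop}

\subsection{Preparing lemmas}
Write $\rk N$ for the rank of sutured Floer homology. We use the terminology of \cite{J10} and these facts from \cite{J08,J10}, for admissible $N$.
\begin{enumerate}
\item[(J1)] $\rk N\ge1$, with equality exactly for products. The rank is unchanged by attaching product 1-handles, and is multiplicative under cutting along a horizontal surface.
\item[(J2)] $N$ can be cut along incompressible product annuli into reduced pieces of rank at most $\rk N$.
\item[(J3)] If $N$ is reduced, horizontally prime and not a product, the support of $SFH(N)$ spans a polytope of dimension $b_1(N)$.
\item[(J4)] Every face of this polytope arises from a taut decomposition along a groomed surface $S$ without closed components. The sutured Floer homology of the result is the summand supported on the face, and the face depends only on $[S]$.
\end{enumerate}

\begin{lem}[\cite{ADS}]\label{lem:ads}
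Let $K\le\Gamma$ be finitely generated. Suppose that every finitely generated $H$ with $K\subsetneq H\le\Gamma$ has a non-zero homomorphism to $\Z$ vanishing on $K$. Then $K$ is relatively convex.
\end{lem}

In particular, in a compact orientable surface with boundary, the group of a connected incompressible subsurface is relatively convex.

\begin{lem}\label{lem:amalg}
Let $\Gamma$ be the fundamental group of a finite graph of groups, and let each vertex group $\Gamma_v$ act on a circularly ordered set $C_v$. Suppose that each edge group $\Gamma_e$ fixes a point in each adjacent set and is relatively convex in the stabiliser of that point. For each edge, suppose given a $\Gamma_e$-equivariant order isomorphism between non-empty invariant subsets of the two adjacent sets. Then the $\Gamma$-set obtained from $\bigsqcup_v\Gamma\times_{\Gamma_v}C_v$ by these identifications has an invariant circular order, and each $C_v$ embeds in it.
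\end{lem}

\begin{proof}
A \emph{cut} of a circularly ordered set is a linear order inducing its circular order. Let $e$ join $v$ to $v'$, with common subset $D$. Order $C_v\cup_DC_{v'}$ by placing, in each cut of $D$, the points of $C_v$ before those of $C_{v'}$. Each point of $E=C_{v'}-D$ now determines a cut of $C_v$.

A cut $\xi$ of $C_v$ gives a linear order on $\Gamma_v/\Gamma_e$: compare the images of the fixed point using $\xi$, and break ties by relative convexity. Insert $\Gamma_v\times_{\Gamma_e}E$ into $C_v$, each point at its cut. Points at the same cut $\xi$ are ordered first by their cosets, and then as in $C_v\cup_DC_{v'}$. This enlarges $C_v$ invariantly and extends the identification to all of the old $C_{v'}$. It does not change the $\Gamma$-set in the statement.

Repeat, visiting each oriented edge infinitely often. In the limit all identifications are bijections, so each $C_v$ has become the whole $\Gamma$-set.
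\end{proof}

It follows that Proposition~\ref{prop:circ} holds for $N$ if it holds for the pieces obtained by cutting along incompressible product annuli, where each edge identifies two pairs of labels. The same is true for a horizontal surface, where each edge identifies two labels. The proposition is clear for products. It also holds for solid tori, whose labels are cyclically arranged strips on a cylinder.

Call an essential annulus \emph{unmixed} if both its boundary curves lie in $R_+$, or both lie in $R_-$.

\begin{lem}\label{lem:unmixed}
Let $N$ be admissible and horizontally prime. If $N$ contains an unmixed annulus, then it is obtained from a non-product solid torus by gluing on products along product annuli. In particular it contains unmixed annuli of both signs.
\end{lem}

\begin{proof}
Say the annulus has its boundary in $R_-$. The frontier of a neighbourhood of its union with $R_-$ is homologous to $R_-$ and has the same Euler characteristic. Its closed components are null-homologous, so by tautness they are tori. These tori are compressible and contain essential curves, so they bound solid tori. Add these to the neighbourhood.

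The result has the stated form and is not a product. Its frontier is horizontal, hence parallel to $R_+$.
\end{proof}

\begin{lem}\label{lem:convex}
Let $N$ be admissible and horizontally prime, with $R_\pm$ connected and with no unmixed annulus. Then $\pi_1(R_\pm)$ is relatively convex in every proper subgroup of $\pi_1(N)$ containing it.
\end{lem}

\begin{proof}
Put $A=\pi_1(R_-)$ and suppose not. By Lemma~\ref{lem:ads} there is a finitely generated $H$ with $A\subsetneq H\subsetneq\pi_1(N)$ and $H_1(H,A;\Q)=0$. Take a compact core $C$ of the corresponding cover that contains $R_-$, and let $R'$ be the rest of $\partial C$. Then $\chi(C)\ge\chi(R_-)$, so $\chi(R')\ge\chi(R_-)$.

The singular and embedded Thurston norms agree \cite{G83}. Hence equality holds, and $C$ is admissible with bottom $R_-$ and top $R'$. Cutting along a lowest horizontal surface, we may assume that $C$ is horizontally prime and not a product. Then $C$ has no unmixed annulus. Otherwise it would have one with boundary in $R_-$ by Lemma~\ref{lem:unmixed}, and so would $N$ by the annulus theorem.

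By subgroup separability \cite{Ag}, a finite cover $C_0$ of $C$ embeds in a finite regular cover of $N$, so that distinct deck translates of $C_0$ have disjoint bottoms. Take $R'$ of least area. By \cite{FHS} the tops of the translates are embedded, meet in essential curves, and cobound no product regions.

Suppose two translates $C_0,C_1$ meet. The top of $C_0\cup C_1$ is homologous to the union of the two bottoms, which is norm-minimising. Additivity of $\chi$ gives $\chi(\partial(C_0\cap C_1))\ge0$. So the top of $C_1$ meets $C_0$ in essential annuli, which is impossible.

Thus $C$ embeds in $N$. Its top is a horizontal surface parallel to neither $R_-$ nor $R_+$, a contradiction. The case of $R_+$ is symmetric.
\end{proof}

\begin{lem}\label{lem:step}
Let $N$ be admissible, and let $S$ be a decomposing surface each of whose components meets both $R_+$ and $R_-$. Suppose the resulting $N'$ is taut, is not a product, and satisfies Proposition~\ref{prop:circ} componentwise. Then there is an equivariant map from $\Lambda(N)$ to a circularly ordered $\pi_1(N)$-set which is constant neither on the positive labels nor on the negative labels.
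\end{lem}

\begin{proof}
Consider the tree dual to $S$ in the universal cover. Each vertex $v$ carries a circularly ordered set $\Lambda_v$ of labels of $N'$. A negative label $n\in\Lambda_v$ is a union of \emph{pieces} of negative labels of $N$ and of lifts $\Sigma$ of components of $S$, glued in the pattern of a tree. It contains at least one piece. Order the $\Sigma$ in $n$ invariantly, using relative convexity of subsurface groups.

At the vertex $v_\Sigma$ across $\Sigma$, the other copy of $\Sigma$ lies in a positive label $p_\Sigma$. The set $\Lambda_{v_\Sigma}-\{p_\Sigma\}$ is linearly ordered. For a piece $x\subset n$, let $x_\Sigma$ be the piece at $v_\Sigma$ lying across the arc of $\partial\Sigma$ nearest to $x$. For any two pieces $x,y\subset n$ we have $x_\Sigma=y_\Sigma$ for all but finitely many $\Sigma$.

We define total preorders $\preceq_k$ on the pieces of every negative label, starting from the trivial preorder. Given $\preceq_k$, compare $x_\Sigma$ with $y_\Sigma$ first by their labels in $\Lambda_{v_\Sigma}-\{p_\Sigma\}$, and then by $\preceq_k$. Let $\preceq_{k+1}$ refine $\preceq_k$ as follows: two $\preceq_k$-equivalent pieces $x,y$ compare as $x_\Sigma,y_\Sigma$ do, for the greatest $\Sigma$ at which these are inequivalent.

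Let $\preceq$ be the limit. If $x$ and $y$ both border $\Sigma$, then no other lift distinguishes them. So they compare under $\preceq$ exactly as $x_\Sigma$ and $y_\Sigma$ do. Treat positive labels symmetrically.

Now insert, immediately after each point of $\Lambda_v$, the chain of equivalence classes of its pieces. For each $\Sigma$, the arcs in which it meets the labels of $N$ receive the same circular preorder from its two sides. Indeed, on both sides the negative arcs form one chain, the positive arcs form another, and the orders on the chains agree. The stabiliser of $\Sigma$ fixes $n$ and $p_\Sigma$, so Lemma~\ref{lem:amalg} applies. All pieces of a label of $N$ are identified, which gives the map.

A non-product component of $N'$ has at least two labels of each sign, and the pieces in them remain distinct.
\end{proof}

\subsection{Main proof}

\begin{proof}[Proof of Proposition~\ref{prop:circ}]
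We induct on $\rk N$. By (J1), (J2) and the remarks after Lemma~\ref{lem:amalg}, we may assume that $N$ is reduced, horizontally prime and not a product. If $b_1(N)=1$, it is a solid torus.

Otherwise apply (J3) and (J4) to an edge of the polytope. This gives a taut decomposition along $S$ whose result has rank at least $2$ and less than $\rk N$. Discard the separating components of $S$. The decomposition remains taut \cite[Lemma 3.5]{G83} and $[S]$ is unchanged, so the rank is unchanged.

Attach product 1-handles away from $S$ to get $N^+$ with $R_\pm$ connected. Since $\Lambda(N)\subset\Lambda(N^+)$, it suffices to treat $N^+$. If it is not horizontally prime, we are done by induction. If it has an unmixed annulus, we are done by Lemma~\ref{lem:unmixed}. So Lemma~\ref{lem:convex} applies to $N^+$.

Suppose $H_1(N^+,R_-;\Q)\neq0$. By duality the same holds for $R_+$. Then Lemmas~\ref{lem:ads} and~\ref{lem:convex} make both $\pi_1(R_\pm)$ relatively convex in $\pi_1(N^+)$, and we place the two ordered sets of labels one after the other.

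Otherwise every non-zero class in $H^1(N^+;\Q)$ is non-zero on both $R_\pm$, so every component of $S$ meets both. By induction, Lemma~\ref{lem:step} applies. The stabiliser of the image of a label is a proper subgroup, so Lemma~\ref{lem:convex} orders the labels of each sign with a given image. Placing the negative ones before the positive ones gives the circular order.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Let $S$ be a minimal genus Seifert surface. Its complement $N$ is admissible. The edges at a vertex of the Bass--Serre tree $T$ of $S$ correspond to $\Lambda(N)$, so they are circularly ordered. Attach a leaf to the midpoint of each edge, with a fixed cyclic order of the three directions there. Then $G$ preserves a circular order on the set $C$ of ends and leaves, each triple being ordered at its median.

The group $\pi_1(S)$ fixes a leaf, and $P$ fixes an end $\xi$ of the axis of the meridian. Since the knot is not fibered, neither $\pi_1(R_\pm)$ is all of $\pi_1(N)$. So $G$ does not fix $\xi$.

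As $H^2(G;\Z)=0$, the action lifts to the totally ordered $\Z$-cover of $C$. The longitude is a product of commutators in $\pi_1(S)$, so it fixes the lifts of a leaf. It therefore also fixes the lifts of $\xi$. Twisting the lifted action by a multiple of the abelianisation, we make the meridian fix them too. Thus $P$ lies in a proper relatively convex subgroup $G_0$, which must have infinite index.

Let $P\subsetneq H\le G_0$ be finitely generated. The corresponding cover has infinite volume, so its compact core has both a boundary torus and a boundary component of genus at least $2$. Hence $b_1(H)\ge3$, and some non-zero homomorphism $H\to\Z$ vanishes on $P$. By Lemma~\ref{lem:ads}, $P$ is relatively convex in $G_0$, and hence in $G$.
\end{proof}

The last paragraph also applies whenever $P$ is bounded above in a left order on $G$. In that case take $G_0$ to be the stabiliser of the down-set generated by $P$.

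\section{Minimal regions}\label{sec:3}

From now on $M$ is as in Theorem~\ref{thm:fol}. The group $G$ is left-orderable, and we fix a left order in which $P$ is convex.

\subsection{Moves}
By \cite{HRS}, the interior of $M$ has an ideal triangulation $\mathcal T$ with a strict angle structure. Let $X\cong\R^3$ be the universal cover and $X^2$ its 2-skeleton. Give each tetrahedron the metric of a fixed regular hyperideal tetrahedron in $\mathbb H^3$. The truncation triangles form planes, each cutting off a \emph{funnel}. Let $Z$ be the funnel stabilised by $P$. No edge has both ends in the same funnel \cite{HRST}.

The \emph{trace} of a set is its intersection with $X^2$. A surface $S$ transverse to $\mathcal T$ has a weight $\wt(S)$, the number of its points on edges. Its \emph{size} is the lexicographically ordered triple (weight, length of trace, area).

If $S$ is closed and consists of discs $d$ bounded by normal curves, then
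\begin{equation}\label{eq:gb}
-\chi(S)=\sum_d a(d),
\end{equation}
where the normalised combinatorial area $a(d)$ is non-negative and vanishes only for triangles \cite{La}. So such a surface has no sphere components, and its torus components are peripheral.

Fix a small $\varepsilon>0$, to be chosen in section~\ref{sec:5}, and put
\[e(S)=-\chi(S)+\varepsilon\wt(S).\]
A sphere is \emph{light} if $e<0$. An embedded disc is \emph{small} if its weight is less than $1/\varepsilon$. A connected set is \emph{large} if no light sphere encloses it.

A \emph{region} is a closed 3-dimensional submanifold with boundary transverse to $\mathcal T$, and we write $e(W)=e(\partial W)$. For regions with transverse boundaries,
\begin{equation}\label{eq:mod}
e(V\cup W)+e(V\cap W)=e(V)+e(W).
\end{equation}
We also compare $e$ for non-compact regions that agree outside a compact set.

\begin{defn}
A \emph{spine} is a compact polyhedron $F_0\subset X^2$ which is connected or has only large components. A \emph{base} is a compact neighbourhood $F$ of $F_0$ in $X^2$. Rescale lengths on $X^2-F_0$ by a factor which is at least $1$, equals $1$ outside $F$, blows up rapidly at $F_0$, and keeps the edges geodesic.

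A \emph{competitor} is a compact region containing $F_0$ such that every component meets $F_0$ and the complement has no compact component. A \emph{move} is a competitor that minimises $e$, then the rescaled length, then area.

A \emph{$P$-move} is defined in the same way in $X/P$, using a spine with large components and competitors that contain $Z/P$ and have compact boundary. We regard it as a subset of $X$, and count $Z$ as part of its base.
\end{defn}

Moves exist as in \cite{JR}. There are finitely many values of $e$ below any bound, the rescaling keeps minimising sequences away from $F_0$, and the maximum principle makes the limit embedded. Inside tetrahedra the boundary consists of least area discs.

A move misses every funnel that its base misses. Indeed, retracting a funnel onto its boundary plane preserves weight and shortens traces, and a minimiser cannot touch the plane.

We argue as if all boundaries were transverse, and shrink regions slightly when convenient. This is justified by the Meeks--Yau trick \cite{MY,FHS,JR}. After a small equivariant shrinking, an exchange of two discs that do not coincide still gains a definite amount. Coincident sheets with opposite co-orientations become disjoint. Intersections of coincident sheets with the same co-orientation can be isotoped away without changing any value of $e$.

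\begin{lem}\label{lem:exch}
Let $W$ be a move, a $P$-move, or a funnel with empty base. Let $\Delta$ be a small disc that misses the base and meets $\partial W$ exactly in $\partial\Delta$. Then $\partial\Delta$ bounds a disc in $\partial W$ of strictly smaller size.
\end{lem}

\begin{proof}
Let $W$ be a move. Surgery along $\Delta$ lowers $e$ by $2-2\varepsilon\wt(\Delta)>0$. To obtain a competitor, we may have to discard a component or fill a compact complementary component. By minimality, this must remove a light sphere $\Delta\cup\Delta'$ with $\Delta'\subset\partial W$. The net effect is to replace $\Delta'$ by $\Delta$, and rounding the corner shows that $\Delta'$ is strictly smaller.

The same argument applies to minimisers in $X/P'$, for $P'\le P$ of finite index. It shows that no intersection circle of two such minimisers bounds a small disc in either boundary; consider a smallest such disc. So their union and intersection have no light boundary spheres. By \eqref{eq:mod} the union, with its compact complementary components filled, is again a minimiser. Taking the union over $P/P'$, we see that a $P$-move also minimises in $X/P'$. Since $\Delta$ embeds in some $X/P'$, the lemma holds for $P$-moves.

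For a funnel, each edge crossing the disc in the boundary plane must also cross $\Delta$. If the weights are equal, projection onto the truncation arcs and triangles compares length and area.
\end{proof}

\subsection{The basic inequality}
A \emph{stack} is a $G$-invariant family of moves, translates of $P$-moves, and funnels, with finitely many orbits and a $G$-invariant total order. We require the base of each member to be covered by earlier funnels and by the interiors of earlier members.

If $V$ is the union of an initial segment of a stack, then all its components are unbounded. Let $V^\circ$ be the union of $V$ with the compact components of its complement.

\begin{lem}\label{lem:disc}
Let $W$ be a member of a stack and $V$ the union of the earlier members. If a curve $c\subset\partial W-V$ bounds a small disc $D$ in $X$, then it bounds a disc in $\partial W-V$ of no greater size.
\end{lem}

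\begin{proof}
Cut $D$, $\partial W$ and the boundaries of the earlier members along their intersections. Among the discs bounded by $c$ that are made of the resulting pieces and are embedded after a small push, choose $\Delta$ of least size.

Suppose $\Delta$ enters an earlier member. By local finiteness there is an earliest such member $W'$. Its base is covered by still earlier members, so $\Delta$ misses that base. By Lemma~\ref{lem:exch}, a circle of $\Delta\cap\partial W'$ that is innermost in $\Delta$ bounds a smaller disc in $\partial W'$. Take the smallest disc in $\partial W'$ bounded by any of the circles. Exchanging it for the corresponding subdisc of $\Delta$ gives a smaller embedded disc, a contradiction.

So $\Delta$ misses $V$, and in particular misses the base of $W$. The same exchange with $W$ shows that $\Delta\subset\partial W$.
\end{proof}

\begin{lem}\label{lem:down}
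Let $W$ be a move or $P$-move in a stack, and $V$ the union of the earlier members. For a $P$-move we compute in $X/P$, and we may leave $Z$ out of $V$. There is a region $V'$ such that
\[e((V\cup W)^\circ)-e(V^\circ)\le e(W)-e(V'\cap W).\]
It is obtained from $V$ by attaching thickened small discs of least size and filling compact complementary components. The only possible light spheres in $\partial(V'\cap W)$ are components of $\partial W$. If $V$ contains the base of $W$, the right-hand side is at most $0$.
\end{lem}

\begin{proof}
Start with $V^\circ$. Suppose a circle of $\partial V^\circ\cap\partial W$ bounds a small disc in $X$. By Lemma~\ref{lem:disc} it bounds a disc $\Delta\subset\partial W$ outside $V$, of least size among all discs with that boundary. Attach a thickening of $\Delta$. This removes the circle and lowers $e$.

If a compact complementary component appears, fill it. This lowers $e$ further unless the boundary of the component is a light sphere $\Delta\cup D$. In that case the two operations together change $e$ by $\varepsilon(\wt\Delta-\wt D)\le0$. Continuing, we reach $V'$ with $e(V')\le e(V^\circ)$, such that no circle of $\partial V'\cap\partial W$ bounds a small disc.

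A light sphere cut by circles has two disc pieces, and one of them is small. So cutting and pasting $\partial V'$ with $\partial W$ creates no light spheres. Up to a small isotopy, $(V\cup W)^\circ$ is obtained from $V'\cup W$ by filling components whose boundaries are not light. Hence $e((V\cup W)^\circ)\le e(V'\cup W)$, and \eqref{eq:mod} gives the inequality.

Suppose $V$ contains the base. If $\partial W$ is a light sphere, then $W\subset V'$ and the right-hand side is $0$. Otherwise $V'\cap W$ can be made into a competitor without increasing $e$, so $e(V'\cap W)\ge e(W)$.
\end{proof}

\begin{lem}\label{lem:count}
In a stack, sum the differences $e((V\cup W)^\circ)-e(V^\circ)$ over representatives $W$ of the orbits of members, computing each modulo the stabiliser of $W$. The sum is non-negative.
\end{lem}

\begin{proof}
A compact complementary component of an initial union either is changed by a member that meets it, or persists to the end. Modulo $G$ there are finitely many possibilities, so these components have bounded diameter.

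Triangulate $X$ equivariantly so that all members and edges are subcomplexes. The quantity $e$ is a sum of contributions of cells, and each contribution changes at only finitely many members. Summing over the cells of a fundamental domain, the differences telescope to $e(V_\infty^\circ/G)$, where $V_\infty$ is the union of the stack. Neither $V_\infty^\circ$ nor its complement has a compact component. So its boundary contains no spheres, and $e\ge0$.
\end{proof}

\section{An invariant chain of normal surfaces}\label{sec:4}

\subsection{Levels}
Let $A\subset X^2$. An \emph{interval} of $A$ is a component of its intersection with an edge. A \emph{sector} is a component of its intersection with a closed face, and its \emph{sides} are the intervals it contains. A \emph{band} is a sector with exactly two sides, on different edges. The \emph{type} of $A$ is its combinatorial pattern of intervals and sectors.

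Fix an integer $L>1/\varepsilon$. A move contains no \emph{long plate}, that is, no sequence of $L$ intervals joined by bands and missing the spine. Drilling one out would raise $-\chi$ by $2$ and lower the weight by $2L$.

\begin{defn}
A \emph{level} is an open set $A\subset X^2$ such that
\begin{enumerate}
\item[(a)] if $A$ contains the base of a move, then it contains the trace of the interior of the move;
\item[(b)] $A$ contains the trace of the interior of each funnel that it meets;
\item[(c)] each face contains finitely many sectors, and each is convex with two or three sides, on different edges.
\end{enumerate}
We regard $A$ as a region by shrinking it slightly and capping its boundary curves with discs. It is \emph{normal} if these discs are triangles and quadrilaterals.
\end{defn}

\begin{lem}\label{lem:min}
Every component of a level $A$ is large. If a region $A^+\supset A$ agrees with $A$ outside a compact set and has no light boundary sphere, then $e(A^+)\ge e(A)$.
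\end{lem}

\begin{proof}
Fix a compact set $\Omega$. Take as spine a graph $F_0\subset A$ which, over a much larger set, has one vertex in each interval and one tree in each sector. A move $W$ with this spine and with base in $A$ has its trace in $A$.

We claim that $W$ has the type of $A$ over $\Omega$. No sector of $W$ there has only one side, or two sides on one edge, since an isotopy would lower the weight. So an interval of $W$ missing $F_0$ borders only bands missing $F_0$. Following them gives a long plate or a component missing $F_0$. Hence there is no such interval, and the claim follows.

If a component of $A$ is not large, apply the claim to that component alone. Then $W$ is a ball with the type of the component, contradicting \eqref{eq:gb}. So all components are large, and in general $F_0$ can be chosen with large components. For large $\Omega$, the modification $A^+$ can be copied on $W$ without creating light spheres. Minimality of $W$ gives the inequality.
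\end{proof}

Let $K\le G$ have a left order. An \emph{environment} is an increasing family of open sets $O_k=kO_1\subset X^2$, $k\in K$, satisfying (b) and the following condition:
\begin{enumerate}
\item[($*$)] Every sector meets an edge. For each tetrahedron $\sigma$, each interval on an edge of $\sigma$ is met by a closed curve in $O_k\cap\partial\sigma$ that crosses this edge exactly once.
\end{enumerate}
Normal levels satisfy ($*$).

A \emph{certificate} is a finite sequence of moves $W_1,\dots,W_n$ such that the base of $W_i$ is covered by $O_1$, by the interiors of $W_1,\dots,W_{i-1}$, and by the interiors of all $kW_j$ with $k<1$. Let $U_1$ be the union of $O_1$ and the traces of the interiors of all $kW_i$ with $k\le1$, over all certificates. The family $U_k=kU_1$ is the \emph{hull} of the environment. Certificates can be concatenated, so every compact subset of $U_1$ is covered using a single one.

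We use two variants.
\begin{itemize}
\item For a $K$-invariant level $B'$ containing the environment, the \emph{hull in $B'$} allows only moves whose interiors have trace in $B'$.
\item The \emph{cusp hull} has $K=G$, and $O_g$ is formed by the funnels $xZ$ with $xP<gP$. Here a certificate may also contain finitely many $P$-moves. Its translates form a stack: the moves $gW_i$ are ordered by $(g,i)$, and immediately after those with $g\in xP$ come $xZ$ and then the $x$-translates of the $P$-moves.
\end{itemize}

\begin{lem}\label{lem:hull}
There is $\delta>0$, depending only on $\mathcal T$ and $\varepsilon$, such that each interval of $U_k$ in any of these hulls has length at least $\delta$ or contains an interval of $O_k$. If the intervals of $O_k$ have length bounded below, then $U_k$ is a normal level.
\end{lem}

\begin{proof}
Conditions (a) and (b) are immediate. We repeatedly use the following observation. Suppose a bounded set misses the environment and meets a certificate. Then the earliest member meeting the set has its base disjoint from it.

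\emph{Sectors.} A sector missing the edges would contain part of a move that can be compressed away. Next, call an interval $I$ a \emph{bridge} in $\sigma$ if every closed curve in $U_k\cap\partial\sigma$ crosses it an even number of times. By ($*$), a bridge misses the environment. The earliest move meeting $I$ has a boundary curve in $\partial\sigma$ that crosses $I$ twice. An innermost such pair of crossings can be removed, lowering the weight. So there are no bridges.

A move whose spine is an arc in a face, with a thin base, approximates the convex hull of the arc. So by (a) the sectors are convex and meet each edge in at most one interval. As there are no bridges, they have at least two sides.

\emph{Lengths.} Let $I=[x,y]$ be a bounded interval. In each adjacent face $f$, let $\alpha_f,\beta_f$ be the angles at $x,y$ of the convex hull of the sides of the sector. Then $\sum_f\cos\alpha_f\ge0$. Otherwise, take as spine a star running just inside the boundaries of these convex hulls from $x$; the move would be a ball extending beyond $x$. Likewise $\sum_f\cos\beta_f\ge0$.

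All finite endpoints of intervals lie in the compact segments between funnels. Hence $\alpha_f+\beta_f\ge\pi-o(1)$ as the length of $I$ tends to $0$, and therefore $\alpha_f+\beta_f\to\pi$ for every $f$. So each adjacent sector is a band whose other side is also short.

We may thus choose $\delta$ so that, if $I$ is shorter than $\delta$, all sectors within $L$ steps of $I$ are bands. If the environment meets these bands, then by ($*$) it meets $I$. Otherwise the earliest move meeting them continues across each band. It then contains a long plate or a component missing its spine, which is impossible.

\emph{Normality.} We now know that $U_k$ is a level. A boundary curve in $\partial\sigma$ that crosses an edge twice gives either a bridge or an outward isotopy lowering the weight. The latter contradicts Lemma~\ref{lem:min}.
\end{proof}

\subsection{Chains}
In a nested family of normal levels whose intervals have length at least $\delta/2$, the type in a face changes only boundedly many times. Indeed, each new bounded interval uses up length $\delta/2$, and between the appearances of new intervals there can only be mergers. It follows that unions and interiors of intersections of such a family are again normal levels, with the eventual type in each face.

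A \emph{chain} is a $G$-invariant nested family of such levels that contains $\emptyset$ and $X^2$ and is closed under these two operations. A \emph{gap} is a pair $(B,B')$ of consecutive members. All changes of type occur at gaps.

Fix a constant $D$, to be chosen in section~\ref{sec:5}. Join two faces that change at a given gap if their combinatorial distance is at most $D$. The components of this graph are the \emph{clusters} of the gap. There are finitely many orbits of clusters, and each is finite modulo its stabiliser $H$.

By \eqref{eq:gb}, $e$ is a sum of contributions $e_\sigma$ of tetrahedra. Define the \emph{defect} of a cluster to be $\sum(e_\sigma(B')-e_\sigma(B))$, summed over the $H$-orbits of tetrahedra with a face in the cluster. Each $e_\sigma$ vanishes on $\emptyset$ and on $X^2$, so
\begin{equation}\label{eq:total}
\text{the defects of the $G$-orbits of clusters sum to zero.}
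\end{equation}

Let $U_k$ be a hull in $B'$, or the cusp hull with $B'=X^2$. For a down-set $t\subset K$, put $U_t=\bigcup_{k\in t}U_k$, and let $U_{t^+}$ be the interior of $B'\cap\bigcap_{k\notin t}U_k$. The cusp hull generates a chain whose gaps have the form $(U_t,U_{t^+})$. We call the one with $t=\emptyset$, if it exists, the \emph{bottom gap}. The funnel $Z$ appears at the \emph{cusp gap}, where $t=\{g:gP\le P\}$. Its stabiliser is $P$.

Call a gap $(B,B')$ with stabiliser $K$ \emph{stable} if, for some left order on $K$, the hull in $B'$ of the constant environment $B$ is equal to $B$.

\begin{lem}\label{lem:stable}
Every gap $(U_t,U_{t^+})$ of a hull with $t\ne\emptyset$ is stable.
\end{lem}

\begin{proof}
Let $K_t$ be the stabiliser of the gap; it preserves $t$. Suppose that for every left order on $K_t$ some certificate over $U_t$, inside $U_{t^+}$, leaves $U_t$. A certificate depends on finitely many inequalities, and the space of left orders is compact. So finitely many certificates suffice.

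Together they use only a compact subset of $U_t$, which lies in $U_g$ for some $g\in t$. Order $K_t$ by declaring $k\prec k'$ if $kg<k'g$, and take the certificate for this order. Its translate by $g^{-1}$, preceded by a certificate for the part of $U_1$ that it uses, is a certificate for the original hull. So its moves lie in $U_g\subset U_t$, a contradiction.
\end{proof}

The next lemma is the only place where Lemmas~\ref{lem:down} and~\ref{lem:count} are needed. It prevents the hull from closing in on the cusp.

\begin{lem}\label{lem:cusp}
Let $(B,B')$ be the cusp gap. Let $B^+\supset B$ be a $P$-invariant region without light boundary spheres, which contains or misses $Z$, and which agrees with $B$ outside $Z$ and a $P$-cocompact set. Then $w:=e(B^+/P)-e(B/P)\ge0$.
\end{lem}

\begin{proof}
Suppose $w<0$. If $B^+$ misses $Z$, make the modification only over a large square in $P\cong\Z^2$. The gain is proportional to the area of the square, and the error is at most proportional to its perimeter. This contradicts Lemma~\ref{lem:min}.

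So let $B^+$ contain $Z$. Choose a large $P$-cocompact spine $F_0\subset B$ as in the proof of Lemma~\ref{lem:min}. Let $W_0$ minimise $e$ among the compact regions in $X/P$ without light boundary spheres whose trace lies between $F_0$ and $B$. By that proof, we may take $W_0$ to have the type of $B$ where $B^+$ differs from $B$. Copying the modification shows that a $P$-move $W$ with spine $F_0$, and with base in $B\cup Z$, satisfies
\[e(W)\le e(W_0)+w<e(W_0).\]

Take a stack from the cusp hull such that the union $V$ of the members before $Z$ covers the part of this base in $B$. Insert $W$ immediately after $Z$, and likewise for its translates. Apply Lemma~\ref{lem:down} to $V$ and $W$.

We claim that the trace of $V'$ lies in $B$. Let $\Delta$ be one of the attached discs. Take as spine a slight enlargement of the trace of $V$ near $\partial\Delta$, with thin slits removed along $\Delta$. A move with this spine and a thin base fills the slits, so it contains $\partial\Delta$, while its base misses $\Delta$. Since $\Delta$ has least size, Lemma~\ref{lem:exch} shows that the move contains $\Delta$. By (a), the trace of $\Delta$ lies in $B$. The filled components lie in $B$ too, since by Lemma~\ref{lem:min} the complement of $B$ has no compact component.

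Hence $e(V'\cap W)\ge e(W_0)>e(W)$. So adding $Z$ and $W$ together strictly lowers $e$. No other member raises $e$, by Lemma~\ref{lem:down}. This contradicts Lemma~\ref{lem:count}.
\end{proof}

\subsection{Splitting infinite clusters}
Let $(B,B')$ be a gap with stabiliser $K$ at which no funnel appears. Call an interval or sector of $B'$ \emph{new} if it misses $B$, and \emph{old} otherwise. Given a small $\eta>0$, shorten each new interval by $\eta$ at both ends, and choose equivariantly a compact subinterval of each interval of $B$. A \emph{tile} is the convex hull of two of these closed intervals that lie on different edges and in one sector of $B'$.

\begin{lem}\label{lem:env}
Let $\mathcal C$ be a cluster of this gap with stabiliser $H\neq1$ and non-positive defect. For any left order on $K$, there is an environment of the following form.

Certain tiles $p$ in $K\cdot\mathcal C$ are assigned down-sets $d(p)\subset K$, equivariantly. For $p$ in $\mathcal C$, the set $d(p)$ contains some but not all elements of $H$. The set $O_k$ is the union of $B$ and the relative interiors of the tiles with $k\notin d(p)$. For some $h\in H$, the type of $O_h$ differs from that of $B$ in a face of $\mathcal C$.
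\end{lem}

\begin{proof}
Suppose first that a sector of $B'$ in $\mathcal C$ contains two sectors of $B$. Take one tile $p$ joining them, and put $d(kp)=\{k':k'<k\}$.

Otherwise $\mathcal C$ has new intervals. We look for equivariant \emph{heights} for them, each a down-set of $H$ or $+\infty$ and not all $+\infty$, such that in every new sector the least height of a side is attained at least twice. Give the old intervals height $-\infty$, and let a tile appear once both its sides have been passed.

This produces an environment. In each tetrahedron, the sectors and the intervals present form subgraphs of the dual complete graph on four vertices. These subgraphs have no vertex of degree one, so each of their edges lies on a cycle. This gives ($*$).

To find the heights, start with any equivariant function $h_0$ from the new intervals to $H$. Put
\[h_{n+1}(i)=\max\Big(h_n(i),\ \max_s\ \min_{j}h_n(j)\Big),\]
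where $s$ runs over the new sectors with side $i$, and $j$ runs over the other sides of $s$. If $h_n(i)$ is bounded in $H$ for some $i$, the limits are the required heights.

Suppose all these sequences are unbounded. Choose $n$ with $h_n>h_0$ everywhere. Let $m(i)\le n$ be the last time that $h(i)$ increased, and let $s(i)$ be the sector responsible, chosen equivariantly. Order the intervals by $(h_n(i),-m(i))$. Then $i$ is the strictly least side of $s(i)$, so $s$ is injective.

The region $B'$ retracts to a 2-complex with a vertex for each piece in a tetrahedron, an edge for each sector, and a 2-cell for each interval. It is obtained from the complex of $B$ by identifying some vertices and adding new cells. We claim that near $\mathcal C$, and modulo $H$, this does not increase the Euler characteristic. The 2-cells $i$ cancel the edges $s(i)$. So the claim holds unless the remaining new edges and vertices have a component which is a finite tree $T$ disjoint from $B$.

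In that case every edge with exactly one end in $T$ has the form $s(i)$. If there is such an edge, take one with $i$ least. The boundary of the 2-cell $i$ crosses another such edge $s(j)$, and then $j<i$, a contradiction. If there is none, then $T$ spans a compact component of $B'$ with Euler characteristic $1$, contradicting \eqref{eq:gb}.

So $-\chi$ of the boundary does not decrease, while the weight increases. The defect is positive, contrary to assumption.
\end{proof}

\begin{prop}\label{prop:chain}
The chain of the cusp hull can be refined, keeping the cusp gap, so that every cluster outside the orbit of the cusp gap is finite and has defect zero. The total defect of the cusp gap is also zero.
\end{prop}

\begin{proof}
Call the gaps other than the bottom gap and the translates of the cusp gap \emph{ordinary}. They are stable by Lemma~\ref{lem:stable}, and no funnel appears at them. Suppose an ordinary gap $(B,B')$ has an infinite cluster $\mathcal C$ of non-positive defect.

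Choose an order on $K$ witnessing stability, take the environment of Lemma~\ref{lem:env}, and insert its hull in $B'$ into the gap. Do the same in all translates. The new gaps are stable: the lowest inherits this from $(B,B')$, and Lemma~\ref{lem:stable} covers the others.

Consider the number of orbits of changes of type in faces. It cannot decrease, and it is bounded. If it stays the same, the number of orbits of pairs of changes that occur at the same gap and within distance $D$ cannot increase. Call the refinement \emph{major} if one of these two numbers changes. There can be only finitely many major refinements.

After $n$ major refinements we use $\eta=\delta/2^{n+3}$. By Lemma~\ref{lem:hull}, a refinement lowers the bound on lengths of intervals by at most $2\eta$. We show below that a refinement which is not major does not lower it. So the bound stays above $\delta/2$, and we always have a chain.

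Suppose the refinement is not major. Then all changes in $\mathcal C$ occur at a single new gap, which is $H$-invariant. Let $A$ be its upper level. Some $O_h$ with $h\in H$ already has a changed type, so $A\subset U_h$. By invariance this holds for all $h\in H$.

In particular, each new interval of $A$ in $\mathcal C$ is present before any tile meets it. So it has length at least $\delta$ by Lemma~\ref{lem:hull}, and the bound on lengths is not lowered.

Suppose $A$ contains all the chosen tiles in $\mathcal C$. Then each chosen tile $p$ lies in $U_k$ for some $k\in d(p)$. Take one certificate realising this for all orbits of tiles. A point of a tile is then covered strictly before the tile appears, by $B$, by a move, or by a tile that appears earlier. Since a point lies in finitely many tiles, it is covered by $B$ or by an earlier move. So we have a certificate over the constant environment $B$. It leaves $B$, contradicting stability.

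Thus $A$ fails to contain some tile. By convexity, some new interval has become shorter by at least $\eta$. The total length of the bounded new intervals, over all orbits of gaps, is finite, and no summand has grown. So only finitely many such refinements occur in a row, and the process ends.

At the end, infinite clusters of ordinary gaps have positive defect. Finite ones have non-negative defect by Lemma~\ref{lem:min}. The cusp gap has non-negative total defect by Lemma~\ref{lem:cusp}. The upper level of a bottom gap misses all funnels, so its defect would be positive by \eqref{eq:gb}. Now \eqref{eq:total} shows that all defects vanish, and that there is no bottom gap and no infinite ordinary cluster.
\end{proof}

\section{Taut foliations}\label{sec:5}

\subsection{The lamination}
The stabiliser of an ordinary gap acts freely on its clusters, so we may order them invariantly. A \emph{step} is one of these finite clusters, or a translate of the cusp gap. The steps form a countable totally ordered $G$-set. Each down-set of steps determines a co-oriented normal surface in $X$. Inside an ordinary gap $(B,B')$, it agrees with $\partial B'$ near the clusters already passed and with $\partial B$ elsewhere.

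None of these surfaces has a peripheral component. To see this, let $(B,B')$ be the cusp gap, and suppose a surface contains a plane parallel to $\partial Z$.
\begin{itemize}
\item If the surface is below the cusp gap, then $Z$ lies in a complementary component of $B$ bounded by such a plane. Adding this component to $B$ lowers $e$.
\item If it is above, then $B'$ has a component consisting of $Z$ and a collar, and by the first case this component misses $B$. Removing it from $B'$ gives an enlargement of $B$ with smaller $e$, since the cusp gap has defect zero.
\end{itemize}
Both cases contradict Lemma~\ref{lem:cusp}.

Realise the steps as open intervals with disjoint closures in a line on which $G$ acts. In each tetrahedron the surface changes at only finitely many steps. Between them, place parallel normal discs, indexed by the points of the line outside all the intervals. Match these across faces by their indices, equivariantly.

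This gives a co-oriented normal lamination $\mathcal L$ of $M$, disjoint from $\partial M$. By \eqref{eq:gb}, every closed leaf has negative Euler characteristic. The complement of $\mathcal L$ consists of the regions $N$ between the two surfaces of a step, taken modulo the stabiliser of the step. This stabiliser is trivial or a conjugate of $P$.

\begin{lem}\label{lem:guts}
If $D$ is large and $\varepsilon$ is small, each $N$ is the union of a compact taut sutured manifold, its \emph{guts}, and a product $F\times I$ attached along the annular sutures. No component of $F$ is compact and planar. Here $\partial M$ counts as a toral suture.
\end{lem}

\begin{proof}
In this proof, ``bounded'' means bounded in terms of $\mathcal T$ alone. Let $B\subset B'$ be the levels of the gap containing the step.

First consider a compact subsurface $F$ of one of the two surfaces, modulo the stabiliser, with bounded boundary length and with $-\chi(F)$ bounded above. We claim that its weight is bounded. By Gauss--Bonnet for the angle structure, it has boundedly many quadrilaterals. Its triangles define a multiplicity function of bounded total variation on the cusp cross-sections. On a plane this function has finite support. On the torus $\partial Z/P$ it vanishes somewhere, because there is no peripheral component. In either case the isoperimetric inequality bounds its sum.

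In each tetrahedron of $M$, at most six complementary pieces of $\mathcal L$ fail to lie between parallel discs. Let $N_0\subset N$ be a neighbourhood of these pieces. The rest of $N$ is an $I$-bundle whose vertical boundary has bounded length.

Consider a component of this bundle whose horizontal boundary $F$ lies entirely on the lower surface, or entirely on the upper one. It occurs only in tetrahedra that change at this step, so it is compact. Add it to $B$ in the first case, or remove it from $B'$ in the second, and delete any light spheres created. This changes $e$ by at most $\chi(F)$ plus a bounded amount. The step has defect zero, so Lemmas~\ref{lem:min} and~\ref{lem:cusp} bound $-\chi(F)$.

Let the guts be the union of $N_0$, these components, and all remaining components with compact planar base. By the claim, its components belong to a finite list of combinatorial types, independent of $D$ and $\varepsilon$. Choose $D$ much larger than their diameters. Then near the guts the two surfaces agree with $\partial B$ and $\partial B'$, and no component of $\partial B$ outside the guts and adjacent to it is compact and planar.

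Let $R'$ be a surface without spheres in the guts, with boundary the sutures, that separates $R_-$ from $R_+$. Replacing $R_-$ by $R'$ in $\partial B$ creates no spheres. So $e(R')\ge e(R_-)$ by Lemmas~\ref{lem:min} and~\ref{lem:cusp}. Since the defect is zero, $e(R_+)=e(R_-)$.

For each member of the finite list in which $R_+$ or $R_-$ fails to minimise $-\chi$ among such surfaces, fix a surface witnessing this. For each reducible member, fix an essential sphere. Choose $\varepsilon$ so small that $1/\varepsilon$ exceeds the weights of all these surfaces and of all the $R_\pm$.

Then in our guts both $R_\pm$ minimise $-\chi$, so they are incompressible and norm-minimising. A fixed essential sphere would be light. It would enclose a compact component of $B$, of $B'$, or of one of their complements, contradicting Lemma~\ref{lem:min}. So the guts are irreducible, and hence taut.
\end{proof}

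\subsection{Main proof}

\begin{proof}[Proof of Theorem~\ref{thm:fol}]
By \cite[Theorem 4.2]{G83}, the guts have taut foliations that are tangent to $R_\pm$ and meet the sutures in suspensions. Any such foliations extend over the products $F\times I$. If $F$ is non-compact, its boundary circles are part of a free basis. If $F$ is compact, it has positive genus, and every orientation-preserving homeomorphism of the interval is a commutator. We obtain a co-oriented foliation of $M$.

This foliation has no torus leaf. There is none in $\mathcal L$. A compact leaf that enters $F\times I$ covers a compact component of $F$. Its disc pieces in the guts lie only in product balls. Capping that component of $F$ along these balls gives a surface of negative Euler characteristic, so the leaf is not a torus.

A torus leaf inside the guts would separate, since the guts embed in $\R^3$ or $T^2\times\R$. By tautness it would separate $R_-$ from $R_+$, and then these would consist of tori, which is impossible.

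Every leaf meeting $\partial M$ has a closed transversal there. So there is no dead end component, and the foliation is taut. By Novikov's theorem its leaves are $\pi_1$-injective.

Let $Q\subset X/P\cong T^2\times\R$ be the component of the guts containing $\partial M$. No component of $F$ is compact and planar, so the sutures of $Q$ are essential in the adjacent leaves. Thus the components of $R_\pm(Q)$ have fundamental groups contained in $P$, and they are annuli. Hence $\partial Q-\partial M$ consists of tori with essential sutures.

Such a torus cannot bound a compact region outside $Q$. That region would contain a compact component of $F$, whose non-abelian fundamental group would inject into $P$. So there is a single torus, and it is parallel to $\partial M$. Therefore $Q\cong T^2\times I$, with a non-zero even number of parallel sutures of some slope $[s]$ on its inner boundary.

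Write $Q=\Sigma\times S^1$, where $\Sigma$ is an annulus and the circle factor has slope $[s]$. For $[\alpha]\ne[s]$, let $\omega$ be the pull-back of a linear 1-form on the torus with kernel $[\alpha]$. Choose a function $u$ on $\Sigma$ that vanishes near $\partial M$ and tends to $\pm\infty$ at the arcs corresponding to $R_\pm$. The form $\omega+du$ is closed and non-singular. Together with $R_\pm$ it defines a foliation of $Q$ that is linear of slope $[\alpha]$ on $\partial M$ and is a suspension on the sutures.

For the slope $[s]$ itself, cut $Q$ along an annulus joining $\partial M$ to a suture and foliate the resulting ideal polygon bundle, as in the proof of \cite[Lemma 2.4]{Ly1}. This gives a suspension of slope $[s]$ on $\partial M$.

Extend each of these foliations of $Q$ over $M$ as above. The results are co-oriented and taut. So every slope is CTF-detected, and every slope other than $[s]$ is strongly CTF-detected.
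\end{proof}

Theorem~\ref{thm:main} follows from Theorems~\ref{thm:order} and~\ref{thm:fol}.

\end{document}
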